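\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,enumerate,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{limit theorems for the spectrum of free sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Brown measure is a discontinuous function of the distribution of an operator. We show that one free addition restores continuity: the sum of two free nonscalar operators has a Brown measure which depends continuously on the summands. For arbitrary complex matrices $A_N$ and $B_N$ with nonscalar limits and a Haar unitary $U_N$, we prove that the eigenvalue distribution of $A_N+U_NB_NU_N^*$ converges almost surely to the Brown measure of the free sum. Neither result assumes normality or any moment. We also determine the limits of Brown measures of sums of many identically distributed free terms. For normal terms these limits are described by the L\'evy--Khintchine triplets of the bi-freely infinitely divisible laws.
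\end{abstract}

\maketitle

\section{introduction}

This paper develops a limit theory for the spectra of sums of free non-normal random variables, and shows that this theory governs the eigenvalues of the corresponding random matrices.

An operator $x$ in a tracial $W^*$-probability space $(\M,\tau)$ is the same as a pair $(\Re x,\Im x)$ of selfadjoint variables, and it has two natural distributions in the plane. The first is
\[
\nu_x(I\times J)=\tau\big(1_I(\Re x)\,1_J(\Im x)\big),
\]
the joint law of left multiplication by $\Re x$ and right multiplication by $\Im x$. If $x$ and $y$ are free, then $\nu_{x+y}$ is Voiculescu's bi-free convolution $\nu_x\boxplus\boxplus\nu_y$ \cite{V14,V15}. Huang and Wang \cite{HW} found all limits of these laws for sums of many identically distributed terms, together with convergence criteria and a L\'evy--Khintchine formula. With Hasebe \cite{HHW}, they showed that such bi-free convolutions converge exactly when the classical ones do. The second distribution is the \emph{Brown measure} \cite{Brown,HS}
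\[
\mu_x=\frac1{2\pi}\nabla_\lambda^2\,\tau(\log|x-\lambda|),
\]
which for a matrix is the eigenvalue distribution. The two agree when $x$ is normal. A free sum of normal operators is in general not normal, and it is then $\mu_x$ that describes the spectrum.

The obstacle to a limit theory for $\mu_x$ is its discontinuity. A large nilpotent Jordan block is close in $*$-distribution to a Haar unitary, but their Brown measures are a point mass and the uniform law on the circle. The transform which linearizes free addition of non-normal operators goes back to the physics literature \cite{FZ,JNPZ,JN}, and was put on a rigorous footing by Belinschi, \'Sniady and Speicher \cite{BSS}. It computes a regularized Brown measure. Whether the regularization can be removed uniformly along a sequence is a separate question, and earlier answers rely on special structure. \'Sniady \cite{Sniady} showed that a Gaussian summand regularizes the Brown measure. Sums with $R$-diagonal terms, and their infinite divisibility, are studied in \cite{BZ,COR,KPZ}. On the matrix side, convergence is known for the single ring model \cite{GKZ,RV}, for its deformations under additional hypotheses \cite{HZ}, for sums of Haar unitaries \cite{BD}, and for polynomials in matrices with independent entries \cite{CGH,CKMYZ,Han}.

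We show that no special structure is needed for sums. If $A_N$ and $B_N$ are any complex matrices converging to nonscalar operators $x$ and $y$, taken free, then almost surely
\[
\mu_{A_N+U_NB_NU_N^*}\Rightarrow\mu_{x+y}.
\]
This is the non-Hermitian form of Voiculescu's addition law \cite{V91}. It requires no information on the eigenvalues or norms of $A_N$ and $B_N$. The Jordan block shows that the word ``nonscalar'' cannot be omitted.

In Section 2 we study Cauchy transforms on a three-dimensional half-space. We prove that a free sum of two nonscalar operators has a Brown measure even without a logarithmic moment, and that this measure is continuous in the summands (Theorem \ref{thm:cont}). Section 3 treats the question of \cite{HW} for Brown measures. We give a convergence criterion (Theorem \ref{thm:crit}), deduce the circular and elliptic laws for arbitrary square integrable summands, and identify the possible limits (Theorem \ref{thm:khin}). For normal summands, the bi-free limit theorem implies convergence of the Brown measures, with the same L\'evy--Khintchine triplet (Theorem \ref{thm:LK}). Section 4 proves the matrix theorem (Theorem \ref{thm:matrix}) and extends it to a growing number of summands. Its main ingredient is a bound for the least singular value of $A+UBU^*-\lambda$, obtained from the $2\times2$ compressions of an idempotent.

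\section{continuity theorems}

\subsection{Cauchy transforms on a half-space}

By an \emph{operator} we mean an element of the $*$-algebra $\widetilde\M$ of operators affiliated with a von Neumann algebra $\M$ having a faithful normal tracial state $\tau$. The algebra may vary from one operator to another, and matrices carry the normalized trace $\tr$. Injective elements of $\widetilde\M$ are invertible in $\widetilde\M$. Put
\[
c_x=(1+x^*x)^{-1/2},\qquad s_x=xc_x .
\]
Operators are \emph{free}, or \emph{identically distributed}, if the contractions $s_x$ are $*$-free, or have the same $*$-moments. For $\lambda\in\C$ and $r\geq0$ let
\[
Q_x(\lambda,r)=\tau\big(1_{[0,r]}(|x-\lambda|)\big),\qquad \Theta_x(r)=1-Q_x(0,r),\qquad m_x(\lambda)=Q_x(\lambda,0).
\]
The number $Q_x(\lambda,r)$ is the largest trace of a projection $p$ with $\|(x-\lambda)p\|\le r$. This gives the standard inequalities \cite{FK}
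\begin{gather}
\Theta_{x+y}(r+r')\le\Theta_x(r)+\Theta_y(r'),\qquad \Theta_{xy}(rr')\le\Theta_x(r)+\Theta_y(r'),\label{eq:tail}\\
Q_x(\lambda,r)\le Q_x(\lambda',r+|\lambda-\lambda'|),\label{eq:shift}\\
Q_x(\lambda,r)+Q_x(\lambda',r')\le1\quad\text{if }r+r'<|\lambda-\lambda'|.\label{eq:disjoint}
\end{gather}

A sequence $x_n$ is \emph{tight} if $\sup_n\Theta_{x_n}(r)\to0$ as $r\to\infty$. We say that $x_n$ \emph{converges} to $x$, and write $x_n\Rightarrow x$, if for every $\lambda\in\C$ the distribution of $|x_n-\lambda|$ converges weakly to that of $|x-\lambda|$. This follows from convergence in measure, and also from convergence in $*$-moments to a bounded operator. For measures, $\Rightarrow$ denotes weak convergence. Convergent sequences are tight. Setting $m_x(\infty)=0$, we get from \eqref{eq:shift} and \eqref{eq:disjoint} that
\begin{equation}\label{eq:usc}
\limsup_n Q_{x_n}(\alpha_n,\delta_n)\le m_x(\alpha)
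\end{equation}
whenever $x_n\Rightarrow x$, $\alpha_n\to\alpha\in\C\cup\{\infty\}$ and $\delta_n\to0$.

Limits can be produced with a free ultrafilter $\uf$. The tight sequences $x_n\in\widetilde\M_n$ form a $*$-algebra by \eqref{eq:tail}. Since $x_n=s_{x_n}c_{x_n}^{-1}$, it is the ring of fractions of the algebra of bounded sequences, with the bounded sequences having a tight inverse as denominators. These denominators have injective images in the tracial ultraproduct $\M_\uf$. Hence the quotient map extends to a $*$-homomorphism $(x_n)\mapsto x_\uf\in\widetilde\M_\uf$. It preserves freeness and equality of distributions, and it vanishes on sequences tending to $0$ in measure.

We identify a point $b=(\lambda,\eta)\in\C\times\R$ with a matrix, and attach to $x$ a selfadjoint operator, by
\[
b=\begin{pmatrix}i\eta&\lambda\\ \bar\lambda&i\eta\end{pmatrix},\qquad \hat x=\begin{pmatrix}0&x\\ x^*&0\end{pmatrix}.
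\]
Thus $\Im b=\eta$, the matrix $b$ is the Euclidean length $|b|$ times a unitary, and $b^{-1}=(\lambda,-\eta)/|b|^2$. Let $\HH=\C\times(0,\infty)$ and $E=\mathrm{id}\otimes\tau$. The \emph{Cauchy transform} of $x$ is
\[
G_x(b)=E\big[(b-\hat x)^{-1}\big]=(g_x(b),-g_x^0(b)),\qquad b\in\HH,
\]
where, with $u=\lambda-x$,
\[
g_x(b)=\tau\big(u(u^*u+\eta^2)^{-1}\big),\qquad g^0_x(b)=\tau\big(\eta(u^*u+\eta^2)^{-1}\big)>0 .
\]
The resolvent bound and the resolvent identity give
\begin{equation}\label{eq:lip}
|G_x(b)|\le\frac1{\Im b},\qquad |G_x(b)-G_x(b')|\le\frac{|b-b'|}{\Im b\,\Im b'}.
\end{equation}
We set $F_x(b)=G_x(b)^{-1}\in\HH$ and $h_x(b)=F_x(b)-b$. Finally, we define the potential
\[
V_x(\lambda,\eta)=\tfrac12\,\tau\log\big(|s_x-\lambda c_x|^2+\eta^2c_x^2\big).
\]

\begin{lem}\label{lem:pot}
The function $V_x$ is smooth on $\HH$ and subharmonic in $\lambda$. It satisfies $V_x(0,1)=0$ and $\nabla V_x=(g_x,g_x^0)$.
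\end{lem}

\begin{proof}
Write $c=c_x$ and $s=s_x$. Let $Z$ be the column with entries $s-\lambda c$ and $\eta c$, and let $K=Z^*Z=c(u^*u+\eta^2)c$. Since $s^*s+c^2=1$, the column $Z$ is an invertible scalar matrix times an isometry. So $K$ has a bounded inverse, and $K=1$ at $(0,1)$. Differentiating $V_x=\frac12\tau(\log K)$ gives
\[
\partial_\eta V_x=\eta\,\tau(cK^{-1}c)=g_x^0,\qquad 2\partial_{\bar\lambda}V_x=\tau(ucK^{-1}c)=g_x.
\]
With $Z'=\partial_\lambda Z$ we have $2\partial_\lambda\partial_{\bar\lambda}V_x=\tau\big(K^{-1}Z'^*(1-ZK^{-1}Z^*)Z'\big)$. This is nonnegative because $ZK^{-1}Z^*$ is a projection.
\end{proof}

\begin{prop}\label{prop:G}
We have $x_n\Rightarrow x$ if and only if $G_{x_n}\to G_x$ pointwise. In this case $G_{x_n}\to G_x$ and $V_{x_n}\to V_x$ locally uniformly on $\HH$. A tight sequence satisfies $G_{x_\uf}=\lim_\uf G_{x_n}$ and has a convergent subsequence.
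\end{prop}

\begin{proof}
Up to the factor $-\eta$, the number $g_x^0(\lambda,\eta)$ is the ordinary Cauchy transform of $|x-\lambda|^2$ at $-\eta^2$. So $x_n\Rightarrow x$ is equivalent to $g^0_{x_n}\to g_x^0$. Assume this. By \eqref{eq:lip}, every subsequence has a further one along which $G_{x_n}$ and $V_{x_n}$ have locally uniform limits $G$ and $V$. Then $V-V_x$ is independent of $\eta$, and hence so is $G-G_x$. Since $|G-G_x|\le2/\eta$, we get $G=G_x$ and $V=V_x$. The identity for $G_{x_\uf}$ holds because a homomorphism takes resolvents to resolvents. Applying it to a subsequence along which $G_{x_n}$ converges proves the last assertion.
\end{proof}

Put $d(b,b')=|b-b'|/\sqrt{\Im b\,\Im b'}$, an increasing function of the hyperbolic distance in $\HH$. Call a map $H:\HH\to\C\times[0,\infty)$ \emph{nonexpansive} if
\begin{equation}\label{eq:nonexp}
|H(w)-H(w')|\le d(w,w')\sqrt{\Im H(w)\,\Im H(w')},\qquad w,w'\in\HH.
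\end{equation}
This property passes to positive multiples and pointwise limits, and it implies
\begin{equation}\label{eq:strict}
d\big(b+H(w),b+H(w')\big)<d(w,w'),\qquad b\in\HH,\ w\ne w'.
\end{equation}

\begin{lem}\label{lem:two}
The map $h_x$ is nonexpansive. Moreover, for $b=(\lambda,\eta)\in\HH$ and $R\ge|F_x(b)|$,
\begin{equation}\label{eq:conc}
Q_x(\lambda,R)\ge\frac{\eta}{\Im F_x(b)}\Big(1-\frac{|F_x(b)|}R\Big)^2 .
\end{equation}
\end{lem}

\begin{proof}
We use the $L^p$ norms of the normalized trace on $M_2(\M)$. They all equal the Euclidean length on $\C\times\R$, and $E$ is contractive for them. Let $r=(b-\hat x)^{-1}$ and $F=F_x(b)$, and define $r',F'$ likewise at $b'$. Then
\[
\|Fr\|_2^2=\|rF\|_2^2=|F|^2g_x^0(b)/\eta=\Im F/\eta .
\]
The operators $v=Fr-1$ and $v'=r'F'-1$ have expectation zero. Therefore $\|v\|_2^2=\Im h_x(b)/\Im b$, and similarly for $v'$. The resolvent identity gives
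\[
F-F'=E\big[Fr\,(b-b')\,r'F'\big]=b-b'+E\big[v(b-b')v'\big].
\]
Thus \eqref{eq:nonexp} follows from the Cauchy--Schwarz inequality.

The projection $p=1_{[0,R]}(|\widehat{x-\lambda}|)$ has trace $Q_x(\lambda,R)$, and $\|r(1-p)\|\le1/R$. Hence
\[
1\le\|Fr\|_1\le\|Fr\|_2\,Q_x(\lambda,R)^{1/2}+|F|/R,
\]
which is \eqref{eq:conc}.
\end{proof}

\subsection{Brown measures}

As $\eta\downarrow0$, the functions $V_x(\cdot,\eta)$ decrease to a function $V_x(\cdot,0)$ which is subharmonic or identically $-\infty$.

\begin{defn}
An operator $x$ \emph{has a Brown measure} if $V_x(\cdot,0)\not\equiv-\infty$ and $\mu_x=\frac1{2\pi}\nabla^2V_x(\cdot,0)$ is a probability measure.
\end{defn}

Both the property and the measure depend only on $G_x$. If $\tau(\log^+|x|)<\infty$, multiplicativity of the Fuglede--Kadison determinant gives $V_x(\lambda,0)=\tau(\log|x-\lambda|)+\tau(\log c_x)$. In that case we recover the usual Brown measure \cite{HS}.

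\begin{prop}\label{prop:brown}
\begin{enumerate}[\quad(1)]
\item If $G_x$ is bounded on $\{|\lambda|\ge r_0\}\times(0,\infty)$ for some $r_0$, then $x$ has a Brown measure.
\item Let $x_n\Rightarrow x$, where all these operators have Brown measures. If
\begin{equation}\label{eq:ui}
\lim_{\eta\downarrow0}\,\limsup_n\,\big[V_{x_n}(\lambda,\eta)-V_{x_n}(\lambda,0)\big]=0
\end{equation}
for almost every $\lambda$, then $\mu_{x_n}\Rightarrow\mu_x$. Condition \eqref{eq:ui} holds at each $\lambda$ with $\limsup_n\sup_\eta|G_{x_n}(\lambda,\eta)|<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
The function $\eta\mapsto\eta g_x^0(0,\eta)$ increases to $1$. Therefore
\begin{equation}\label{eq:growth}
V_x(0,r)\le rg_x^0(0,r)\log r\le\log r\quad(r\ge1),\qquad V_x(0,r)\sim\log r\quad(r\to\infty).
\end{equation}
For $|\lambda|\le r$ we have $|V_x(\lambda,r)-V_x(0,r)|\le1$ by \eqref{eq:lip}. In particular $V_x(\lambda,0)\le1+\log^+|\lambda|$ for every operator $x$.

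(1) Let $|\lambda|=r$ be large. By \eqref{eq:disjoint}, $\eta g_x^0(\lambda,\eta)\le\Theta_x(r/3)+9\eta^2/r^2$. Use this for $1\le\eta\le r$ and the hypothesis for $\eta\le1$. Integration gives
\[
V_x(\lambda,0)\ge V_x(0,r)-\Theta_x(r/3)\log r-C.
\]
So $V_x(\lambda,0)\sim\log|\lambda|$ at infinity, and $\mu_x$ has mass one by Jensen's formula.

(2) Proposition \ref{prop:G} and \eqref{eq:ui} give $V_{x_n}(\cdot,0)\to V_x(\cdot,0)$ almost everywhere. These subharmonic functions are locally uniformly bounded above, so they converge in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Hor}. Taking Laplacians proves the first claim. The second follows from $\partial_\eta V_{x_n}\le|G_{x_n}|$.
\end{proof}

\subsection{Free sums}

We first extend subordination to our unbounded setting.

\begin{prop}\label{prop:sub}
Let $S=x_1+\dots+x_k$ be a sum of free operators, and let $b\in\HH$. There are $\omega_1,\dots,\omega_k\in\HH$ such that $\Im\omega_j\ge\Im b$ and
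\begin{equation}\label{eq:sub}
F_{x_j}(\omega_j)=F_S(b)\quad(1\le j\le k),\qquad \sum_{j=1}^kh_{x_j}(\omega_j)=F_S(b)-b .
\end{equation}
If the $x_j$ are identically distributed, the $\omega_j$ can be taken equal. Moreover, if $x_n\Rightarrow x$ and $y_n\Rightarrow y$, where $x_n$ is free from $y_n$ and $x$ from $y$, then $x_n+y_n\Rightarrow x+y$.
\end{prop}

\begin{proof}
The operators $\hat x_j$ are free over $M_2(\C)$. For two bounded summands, \cite[Theorem 2.2]{BMS} provides holomorphic selfmaps $\omega_j$ of $\{w\in M_2(\C):\Im w>0\}$ satisfying $\Im\omega_j(b)\ge\Im b$ and \eqref{eq:sub}. It also identifies $\omega_1(b)$ as the limit of the iterates of $w\mapsto b+h_{x_2}(b+h_{x_1}(w))$. This map preserves $\HH$, so $\omega_j(\HH)\subset\HH$. Composition gives the case of $k$ bounded summands. The map $w\mapsto G_{x_1}(w^{-1})=w+O(\|w\|^2)$ is a convergent power series, and is injective near $0$. So for identically distributed summands the $\omega_j(b)$ agree when $\Im b$ is large, and hence everywhere.

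For unbounded summands, replace $x_j$ by $x_j^L=x_j1_{[0,L]}(|x_j|)$ and let $L\to\infty$. The truncations and their sum $S_L$ converge in measure, so $F_L=F_{S_L}(b)\to F_S(b)$. The corresponding points $\omega_j=(\lambda_j,\eta_j)$ satisfy $\Im b\le\eta_j\le|F_L|$. By \eqref{eq:conc},
\[
Q_{x_j^L}(\lambda_j,2|F_L|)\ge\frac{\Im b}{4|F_L|}.
\]
Tightness and \eqref{eq:disjoint} show that $\lambda_j$ stays bounded. Any limit point of $(\omega_1,\dots,\omega_k)$ then has the required properties.

For two summands $x,y$, equation \eqref{eq:sub} gives $\omega_1=b+h_y(\omega_2)$ and $\omega_2=b+h_x(\omega_1)$. This system has only one solution in $\HH^2$, by \eqref{eq:strict}. Hence $G_{x+y}$ is determined by $G_x$ and $G_y$. It follows that $\lim_\uf G_{x_n+y_n}=G_{x_\uf+y_\uf}=G_{x+y}$ for every $\uf$, which proves the last assertion.
\end{proof}

For nonscalar operators $x$ and $y$, define
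\[
\mathcal E(x,y)=\{\alpha+\beta:\ m_x(\alpha)+m_y(\beta)\ge1\}.
\]
This set is finite. Indeed, applying Lagrange interpolation polynomials to $x$ shows that the kernel of $x-\alpha$ meets trivially the closed span of finitely many other such kernels. Thus $\sum_\alpha m_x(\alpha)\le1$, and likewise for $y$. In a pair $(\alpha,\beta)$ as above, one of the two masses lies in $[1/2,1)$. There are finitely many such eigenvalues, and each leaves finitely many choices for the other.

The next estimate is the non-normal counterpart of Belinschi's theorem on the boundedness of free convolution densities \cite{Bel}.

\begin{prop}\label{prop:wegner}
Let $x_n\Rightarrow x$ and $y_n\Rightarrow y$, where $x_n$ is free from $y_n$ and $x,y$ are nonscalar. Let $K\subset\C$ be closed and disjoint from $\mathcal E(x,y)$. There is a constant $C$ such that $|G_{x_n+y_n}|\le C$ on $K\times(0,\infty)$ for all large $n$.
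\end{prop}

\begin{proof}
We claim that for some $\delta\in(0,1)$ and all large $n$,
\begin{equation}\label{eq:nondeg}
Q_{x_n}(\alpha,\delta)+Q_{y_n}(\beta,\delta)\le1-\delta\qquad\text{whenever }\alpha+\beta\in K.
\end{equation}
Otherwise this fails along a subsequence, with $\delta_n\to0$ and with points $\alpha_n\to\alpha$ and $\beta_n\to\beta$ in the Riemann sphere. Then $m_x(\alpha)+m_y(\beta)\ge1$ by \eqref{eq:usc}. Both terms are less than $1$, so both are positive. Hence $\alpha$ and $\beta$ are finite and $\alpha+\beta\in K\cap\mathcal E(x,y)$, a contradiction.

Let $b=(\lambda,\eta)$ with $\lambda\in K$, and suppose that $F=F_{x_n+y_n}(b)$ satisfies $|F|\le\delta^2/4$. The points $\omega_j=(\lambda_j,\eta_j)$ of \eqref{eq:sub} satisfy $\omega_1+\omega_2=F+b$. So $\eta_1+\eta_2>\Im F$ and $|\lambda_1+\lambda_2-\lambda|\le\delta/2$. By \eqref{eq:shift} and \eqref{eq:conc},
\begin{align*}
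Q_{x_n}(\lambda_1,\delta)+Q_{y_n}(\lambda-\lambda_1,\delta)&\ge Q_{x_n}(\lambda_1,\delta/2)+Q_{y_n}(\lambda_2,\delta/2)\\
&\ge\frac{\eta_1+\eta_2}{\Im F}\Big(1-\frac\delta2\Big)^2>1-\delta .
\end{align*}
This contradicts \eqref{eq:nondeg}. We may therefore take $C=4/\delta^2$.
\end{proof}

\begin{thm}\label{thm:cont}
\emph{(Continuity of the Brown measure)} Let $x$ and $y$ be free nonscalar operators. Then $x+y$ has a Brown measure. If $x_n\Rightarrow x$ and $y_n\Rightarrow y$, with $x_n$ free from $y_n$, then $x_n+y_n$ has a Brown measure for large $n$, and
\[
\mu_{x_n+y_n}\Rightarrow\mu_{x+y}.
\]
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:wegner} to constant sequences, with $K$ the complement of a large open disc. Proposition \ref{prop:brown}(1) shows that $x+y$ has a Brown measure. By \eqref{eq:usc}, $x_n$ and $y_n$ are nonscalar for large $n$, so the same holds for $x_n+y_n$. We have $x_n+y_n\Rightarrow x+y$ by Proposition \ref{prop:sub}. Proposition \ref{prop:wegner} with $K=\{\lambda\}$ gives \eqref{eq:ui} outside a finite set, and Proposition \ref{prop:brown}(2) applies.
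\end{proof}

\section{limit theorems and infinite divisibility}

Let $x_n$ be arbitrary operators, let $k_n\ge3$ be integers tending to infinity, and let $S_n$ be a sum of $k_n$ free copies of $x_n$. The following question is the spectral counterpart of \cite[Problem 3.1]{HW}.

\begin{problem}
When do the Brown measures of $S_n$ converge, and which measures occur as limits?
\end{problem}

For identical summands there is an estimate which holds without any hypothesis. Its prototype on the line is the Lipschitz property of inverse subordination functions in \cite{BB}.

\begin{lem}\label{lem:expand}
If $S$ is a sum of $k\ge3$ free copies of an operator $x$, then
\begin{equation}\label{eq:expand}
|b-b'|\le4\,|F_S(b)-F_S(b')|,\qquad b,b'\in\HH.
\end{equation}
Every operator $S$ satisfying \eqref{eq:expand} has a Brown measure.
\end{lem}

\begin{proof}
The common subordination point $\omega$ for $b$ satisfies
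\begin{equation}\label{eq:iid}
\omega=b+(k-1)h_x(\omega),\qquad F_S(b)=\omega+h_x(\omega).
\end{equation}
In particular $(k-1)\Im h_x(\omega)<\Im\omega$. If $\omega'$ corresponds to $b'$, then \eqref{eq:nonexp} gives $(k-1)|h_x(\omega)-h_x(\omega')|\le|\omega-\omega'|$. It follows that $|b-b'|\le2|\omega-\omega'|$ and $|F_S(b)-F_S(b')|\ge\frac12|\omega-\omega'|$, proving \eqref{eq:expand}. By \eqref{eq:expand}, the set where $|G_S|\ge1$ has diameter at most $8$. So Proposition \ref{prop:brown}(1) applies.
\end{proof}

The role of the scaled $R$-transforms is played here by
\[
\phi_n(b)=k_n\big(bG_{x_n}(b)b-b\big)=-bG_{x_n}(b)\,k_nh_{x_n}(b).
\]
The equivalence in the next theorem follows the pattern of Bercovici and Pata \cite{BP}; see \cite{BPV} for bounded operator-valued variables. The point of the theorem is its conclusion about Brown measures.

\begin{thm}\label{thm:crit}
\emph{(Convergence criterion)} The following are equivalent.
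\begin{enumerate}[\quad(1)]
\item $S_n\Rightarrow S$ for some operator $S$.
\item $\phi_n$ converges pointwise on $\HH$ to a function $\phi$ with $\phi(0,\eta)=o(\eta)$ as $\eta\to\infty$.
\end{enumerate}
If they hold, then $x_n\to0$ in measure, and $F_S(b)$ is the unique solution $w\in\HH$ of
\begin{equation}\label{eq:phi}
w+\phi(w)=b .
\end{equation}
Furthermore, $S$ has a Brown measure and $\mu_{S_n}\Rightarrow\mu_S$.
\end{thm}

\begin{proof}
Put $H_n=k_nh_{x_n}$, and assume (1). For fixed $b$, the points $\omega_n$ of \eqref{eq:iid} satisfy
\[
H_n(\omega_n)=F_{S_n}(b)-b,\qquad \omega_n=F_{S_n}(b)-H_n(\omega_n)/k_n\to F_S(b).
\]
The formula defining $H_n$ gives a holomorphic map on $\{w\in M_2(\C):\Im w>0\}$ with $\Im H_n\ge0$. (For bounded operators see \cite{BMS}; the general case follows by truncation.) Since $H_n(\omega_n)$ is bounded, these maps are locally uniformly bounded. Each limit point $H$ satisfies $H(F_S(b))=F_S(b)-b$ for all $b\in\HH$. The map $F_S$ inherits \eqref{eq:expand}, so $F_S(\HH)$ is open in $\HH$ by invariance of domain. Real analyticity now shows that $H_n$ has a single limit $H$ on $\HH$.

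In particular $h_{x_n}\to0$. Thus $G_{x_n}(b)\to b^{-1}$, $x_n\to0$ in measure, and $\phi_n\to\phi=-H$. The point $F_S(b)$ solves \eqref{eq:phi}, and it is the only solution by \eqref{eq:strict}. For $b=(0,\eta)$ and $\eta\to\infty$ we have $F_S(b)=b+o(\eta)$, so eventually $d(b,F_S(b))\le1$. Then \eqref{eq:nonexp} gives $|H(b)|\le3|H(F_S(b))|=o(\eta)$. This proves (2).

Conversely, (2) gives $G_{x_n}(b)\to b^{-1}$, and hence $H_n\to-\phi$. Let $w=(0,\eta)$ with $\eta$ large. Then
\[
b_n=w-(k_n-1)h_{x_n}(w)\to w+\phi(w)\in\HH.
\]
The first equation of \eqref{eq:iid} has a unique solution by \eqref{eq:strict}, so $F_{S_n}(b_n)=F_{x_n}(w)\to w$. By \eqref{eq:lip},
\[
\limsup_n|G_{S_n}(w)-w^{-1}|\le\frac{|\phi(w)|}{\eta(\eta-|\phi(w)|)}=o(1/\eta).
\]
Consequently $\liminf_n\tau\big(\eta^2(\eta^2+|S_n|^2)^{-1}\big)\to1$ as $\eta\to\infty$, and $S_n$ is tight. By the first part, all its limit points have the Cauchy transform determined by \eqref{eq:phi}. This proves (1).

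Finally, $S$ has a Brown measure by Lemma \ref{lem:expand}. The numbers $\ell_n(\lambda)=\inf_\eta|F_{S_n}(\lambda,\eta)|$ satisfy
\begin{equation}\label{eq:onepoint}
\ell_n(\lambda)+\ell_n(\lambda')\ge|\lambda-\lambda'|/4 .
\end{equation}
Consider any subsequence. Either $\liminf\ell_n(\lambda)>0$ for all $\lambda$, or $\ell_n(\lambda_0)\to0$ along a further subsequence for some $\lambda_0$. In the second case \eqref{eq:onepoint} gives $\liminf\ell_n(\lambda)>0$ for all $\lambda\ne\lambda_0$. In both cases Proposition \ref{prop:brown}(2) yields a subsequence of Brown measures converging to $\mu_S$. Hence $\mu_{S_n}\Rightarrow\mu_S$.
\end{proof}

The limit can be computed from $\phi$. If $w=(\kappa,\theta)$ solves \eqref{eq:phi} for $b=(\lambda,\eta)$, then Lemma \ref{lem:pot} shows that $\mu_S$ is the distributional limit, as $\eta\downarrow0$, of $\frac1{2\pi}\operatorname{div}_\lambda(\kappa/|w|^2)$.

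\begin{example}\label{ex:clt}
(Circular and elliptic laws) Let $x$ be any operator with $\tau(x^*x)=1$, $\tau(x)=0$ and $\tau(x^2)=t$. Take $x_n=x/\sqrt n$ and $k_n=n$. The identity
\begin{equation}\label{eq:expansion}
b(b-\hat y)^{-1}b-b=\hat y+\hat y(b-\hat y)^{-1}\hat y
\end{equation}
and bounded strong convergence of the resolvents give
\[
\phi_n(b)=E\big[\hat x(b-\hat x_n)^{-1}\hat x\big]\longrightarrow E[\hat xb^{-1}\hat x]=(t\bar\lambda,-\eta)/|b|^2 .
\]
The limit depends only on $t$. Taking for $x$ an elliptic operator, whose distribution is fixed by this summation, identifies $\mu_S$: it is the image of the uniform law on the unit disc under $\kappa\mapsto\kappa+t\bar\kappa$ \cite{BL}. Thus the free central limit theorem holds for Brown measures under a second moment assumption alone.
\end{example}

\begin{example}
(Compound Poisson laws) Let $r>0$. Let $x_n$ be the direct sum of an arbitrary operator $y$, with weight $r/n$, and of $0$, with weight $1-r/n$. For $k_n=n$ we have $\phi_n(b)=r(bG_y(b)b-b)$. So the Brown measures of $S_n$ converge, whatever the tails of $y$ may be.
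\end{example}

An operator is \emph{freely infinitely divisible} if for every $m$ it has the distribution of a sum of $m$ free identically distributed operators. By Lemma \ref{lem:expand}, all such operators have Brown measures.

\begin{thm}\label{thm:khin}
\emph{(Characterization of the limit laws)} Let $\mu$ be a probability measure on $\C$. Then $\mu_{S_n}\Rightarrow\mu$ if and only if $S_n$ is tight and all its limit points have Brown measure $\mu$. The measures which occur as such limits are exactly the Brown measures of freely infinitely divisible operators.
\end{thm}

\begin{proof}
In view of Proposition \ref{prop:G} and Theorem \ref{thm:crit}, the first assertion follows once we show that tightness of $\mu_{S_n}$ implies tightness of $S_n$. By \eqref{eq:onepoint} there is $\lambda_n\in\{0,1\}$ with $\ell_n(\lambda_n)\ge1/8$. Therefore
\[
V_{S_n}(\lambda_n,0)\ge V_{S_n}(\lambda_n,1)-8\ge-9 .
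\]
Given $\eps>0$, choose $r\ge1$ such that $\mu_{S_n}(\{|\lambda-\lambda_n|<r\})\ge1-\eps$ for all $n$. On the circle $|\lambda-\lambda_n|=R>r$ we have $V_{S_n}(\lambda,0)\le V_{S_n}(0,R)+2$. Jensen's formula and \eqref{eq:growth} give
\[
(1-\eps)\log(R/r)\le11+\tau\big(R^2(R^2+|S_n|^2)^{-1}\big)\log R .
\]
For a large $R$ independent of $n$, the trace is thus at least $1-2\eps$. So $\Theta_{S_n}(R)\le4\eps$, and $S_n$ is tight.

Now let $\mu_{S_n}\Rightarrow\mu$. Passing to a subsequence, we may assume that $S_n$ converges, and then $\mu=\mu_{S_\uf}$. Fix $m$, and split $S_n$ into $m$ sums of $\lfloor k_n/m\rfloor$ terms and a remainder of fewer than $m$ terms. By Theorem \ref{thm:crit}, each of the $m$ sums converges, with $\phi/m$ in place of $\phi$, and the remainder tends to $0$ in measure. Hence $S_\uf$ is a sum of $m$ free identically distributed operators. Conversely, a freely infinitely divisible operator has the distribution of $S_n$ for suitable $x_n$, so its Brown measure occurs.
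\end{proof}

We next take $x_n$ normal, with spectral distribution $\nu_n$, which is the setting of \cite{HW}. By \cite{HHW}, the bi-free powers $\nu_n^{\boxplus\boxplus k_n}$ converge weakly if and only if the classical powers $\nu_n^{*k_n}$ do. (Either convergence forces $\nu_n\Rightarrow\delta_0$.) The two limits have the same triplet $(v,A,\rho)$, consisting of a vector, a covariance matrix and a L\'evy measure on $\C=\R^2$. In this case, classical theory \cite[Chapter 15]{Kal} gives
\begin{equation}\label{eq:gen}
k_n\!\int f\,d\nu_n\to\partial_vf(0)+\frac12\sum_{i,j}A_{ij}\partial_i\partial_jf(0)+\int\Big[f(\zeta)-\frac{\partial_\zeta f(0)}{1+|\zeta|^2}\Big]d\rho(\zeta)
\end{equation}
for every bounded $C^2$ function $f$ with $f(0)=0$. Here $\partial_v$ and $\partial_\zeta$ denote directional derivatives.

\begin{thm}\label{thm:LK}
\emph{(L\'evy--Khintchine representation)} For normal summands, $S_n$ converges if and only if $\nu_n^{\boxplus\boxplus k_n}$ converges weakly. If the bi-free limit has triplet $(v,A,\rho)$, then $\mu_{S_n}\Rightarrow\mu_S$, where $G_S$ is determined by \eqref{eq:phi} and
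\begin{equation}\label{eq:LK}
\phi(b)=\hat v+\frac{(t\bar\lambda,-\sigma\eta)}{|b|^2}+\int\Big[b(b-\hat\zeta)^{-1}b-b-\frac{\hat\zeta}{1+|\zeta|^2}\Big]d\rho(\zeta).
\end{equation}
Here $b=(\lambda,\eta)$, $\sigma=A_{11}+A_{22}$ and $t=A_{11}-A_{22}+2iA_{12}$. The function $\phi$ determines the triplet, and every weak limit of Brown measures of such sums arises in this way.
\end{thm}

\begin{proof}
We have $\phi_n(b)=k_n\int f_b\,d\nu_n$ for the bounded smooth function
\[
f_b(\zeta)=b(b-\hat\zeta)^{-1}b-b=\hat\zeta+\hat\zeta b^{-1}\hat\zeta+O(|\zeta|^3).
\]
If the bi-free powers converge, \eqref{eq:gen} shows that $\phi_n$ tends to \eqref{eq:LK}. Since
\begin{equation}\label{eq:axis}
f_{(0,\eta)}(\zeta)=\frac{(\eta^2\zeta,\,-\eta|\zeta|^2)}{\eta^2+|\zeta|^2},
\end{equation}
dominated convergence gives $\phi(0,\eta)=o(\eta)$. So Theorem \ref{thm:crit} applies.

For uniqueness, \eqref{eq:expansion} gives
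\[
-\frac{\Im\phi(b)}\eta=\int\frac{d\varrho(\zeta)}{|\lambda-\zeta|^2+\eta^2},\qquad \varrho=\sigma\delta_0+|\zeta|^2\rho .
\]
Applying $-\frac\eta{2\pi}\partial_\eta$ turns the kernel into the approximate identity $\pi^{-1}\eta^2(|\lambda-\zeta|^2+\eta^2)^{-2}$. Hence $\phi$ determines $\sigma$ and $\rho$. What remains of \eqref{eq:LK} is the function $v+t\bar\lambda/|b|^2$, which determines $v$ and $t$, and thus $A$.

Conversely, suppose that $S_n$ converges. By Theorem \ref{thm:crit} and \eqref{eq:axis}, the sequences
\[
k_n\int\frac{\zeta\,d\nu_n}{1+|\zeta|^2}\qquad\text{and}\qquad k_n\int\frac{|\zeta|^2\,d\nu_n}{1+|\zeta|^2}
\]
are bounded, and $\limsup_nk_n\nu_n(\{|\zeta|>\eta\})\le2|\phi(0,\eta)|/\eta\to0$. Truncation and Chebyshev's inequality show that $\nu_n^{*k_n}$ is tight. By the two preceding paragraphs, all its limit points have the same triplet. So the classical powers converge, and therefore the bi-free ones do. The last assertion follows from Theorem \ref{thm:khin} by passing to a subsequence.
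\end{proof}

In particular, every planar law in the domain of attraction of a classical stable law satisfies a limit theorem for Brown measures, with the same normalization. We do not know whether $\mu_S$ alone determines the triplet.

We end this section with summands that are not identically distributed. The distance from $x$ to the scalars is measured by
\[
D(x)=\inf\{r>0:\ Q_x(\alpha,r)\ge1-r\text{ for some }\alpha\in\C\},
\]
which is subadditive by \eqref{eq:tail}.

\begin{prop}
\emph{(Infinitesimal arrays)} Let $T_n=x_{n1}+\dots+x_{nk_n}$ be sums of free operators with $\max_jD(x_{nj})\to0$. If $T_n\Rightarrow T$ and $T$ is nonscalar, then $T$ and all but finitely many $T_n$ have Brown measures, and $\mu_{T_n}\Rightarrow\mu_T$.
\end{prop}

\begin{proof}
By \eqref{eq:usc} there is $\delta>0$ with $D(T_n)>3\delta$ for large $n$. Let $y_n$ be the first partial sum with $D(y_n)\ge\delta$, and put $z_n=T_n-y_n$. For large $n$ we have $D(y_n)<2\delta$, and so $D(z_n)>\delta$. Thus $T_n$ has a Brown measure by Theorem \ref{thm:cont}.

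Given $0<\eps<1/6$, tightness provides $\eta$ with $|F_{T_n}(0,\eta)|\le(1+\eps)\eta$ for all $n$. Apply \eqref{eq:conc} to $y_n$ at its subordination point, with $R_\eps=(1+\eps)\eta/\eps$. This yields $\alpha_n(\eps)\in\C$ such that $Q_{y_n}(\alpha_n(\eps),R_\eps)\ge1-3\eps$. By \eqref{eq:disjoint}, $|\alpha_n(\eps)-\alpha_n(\eps')|\le R_\eps+R_{\eps'}$. With $\alpha_n=\alpha_n(1/7)$, the sequence $y_n-\alpha_n$ is therefore tight, and so is $z_n+\alpha_n$. Their limit points are nonscalar, because $D\ge\delta$ along both sequences. Now apply Proposition \ref{prop:sub} and Theorem \ref{thm:cont} along subsequences.
\end{proof}

\section{eigenvalues of random sums}

We now show that Theorem \ref{thm:cont} remains true when freeness is replaced by a random rotation.

\begin{thm}\label{thm:matrix}
\emph{(Addition law for arbitrary matrices)} Let $A_N,B_N\in M_N(\C)$ satisfy $A_N\Rightarrow x$ and $B_N\Rightarrow y$, where $x$ and $y$ are free nonscalar operators. Let $U_N$ be Haar distributed on the unitary group. Then, almost surely, the eigenvalue distribution of
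\[
X_N=A_N+U_NB_NU_N^*
\]
converges weakly to $\mu_{x+y}$.
\end{thm}

As usual in Girko's Hermitization method \cite{BC}, we must control the least singular value of $X_N-\lambda$ and the number of small singular values. Fix $\lambda$ outside the countable set formed by $\mathcal E(x,y)$ and the eigenvalues of all the matrices $A_N+B_N$. Constants $C$ may depend on $\lambda$ and on the two sequences, but not on $N$. We drop the index $N$ and put
\[
A'=\lambda-A,\qquad B'=UBU^*,\qquad X-\lambda=B'-A'.
\]
The polynomial $f(U)=\det(UB-A'U)$ does not vanish at $U=1$. So $X-\lambda$ is almost surely invertible, and we may define
\[
\Pi=\begin{pmatrix}1\\ B'\end{pmatrix}(B'-A')^{-1}\begin{pmatrix}-A'&1\end{pmatrix}.
\]
This is an idempotent on $\C^2\otimes\C^N$. Its range is the graph of $B'$, its kernel is the graph of $A'$, and $(X-\lambda)^{-1}$ is one of its four blocks. For $u,v\in\C^N$ consider the $2\times2$ matrix
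\[
\Pi_{u,v}=(1\otimes u^*)\,\Pi\,(1\otimes v).
\]
We first bound the eigenvalues of these matrices. The idea of using local perturbations of $U$ comes from Rudelson and Vershynin \cite{RV}.

\begin{lem}\label{lem:radius}
With probability at least $1-CN^{-2}$, the matrix $\Pi_{u,v}$ has spectral radius at most $CN^7$ for all unit vectors $u,v$.
\end{lem}

\begin{proof}
Fix a unit vector $w$ and put $R_z=1+(z-1)ww^*$. We have
\[
R_zB'-A'R_z=B'-A'+(z-1)\begin{pmatrix}-A'&1\end{pmatrix}(1\otimes ww^*)\begin{pmatrix}1\\ B'\end{pmatrix}.
\]
Sylvester's determinant identity therefore gives
\[
P_U(z):=f(R_zU)=f(U)\det\big(1+(z-1)\Pi_{w,w}\big).
\]
Almost surely this is a nonzero polynomial of degree at most two. If $\Pi_{w,w}$ has an eigenvalue of modulus greater than $K$, then $P_U$ has a zero within $1/K$ of $1$. Let $\zeta$ be uniform on the unit circle and independent of $U$. Then $R_\zeta U$ is Haar distributed, and $P_{R_\zeta U}(z)=P_U(\zeta z)$. Given $U$, the probability that $\zeta$ lies within $1/K$ of a zero of $P_U$ is at most $2/K$. Hence the spectral radius of $\Pi_{w,w}$ exceeds $K$ with probability at most $2/K$.

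Let $\mathcal W$ be the set of vectors with at most four nonzero coordinates, all having real and imaginary parts in $\{0,\dots,4\}$. It has at most $CN^4$ elements. Taking $K=N^6$, we find that with probability at least $1-CN^{-2}$,
\[
|\operatorname{Tr}\Pi_{w,w}|\le CK,\qquad|\det\Pi_{w,w}|\le CK^2,\qquad w\in\mathcal W.
\]
These two functions are polynomials in $(\bar w,w)$ of bidegrees $(1,1)$ and $(2,2)$. Each monomial involves at most four coordinates. Interpolation in those coordinates bounds the coefficients by $CK$ and $CK^2$, respectively. The trace and determinant of $\Pi_{u,v}$ are the same polynomials evaluated at $(\bar u,v)$. A unit vector has $\ell^1$ norm at most $\sqrt N$, so they are bounded by $CKN$ and $CK^2N^2$. The lemma follows.
\end{proof}

Thus a large compression $\Pi_{u,v}$ is nearly nilpotent. A linear space of nilpotent $2\times2$ matrices has dimension at most one, and the next lemma uses a quantitative form of this fact.

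\begin{lem}\label{lem:product}
Let $\Pi$ be a nonzero idempotent on $\C^2\otimes\C^N$, and let $K\ge1$. Suppose that $\Pi_{u,v}$ has spectral radius at most $K$ for all unit vectors $u,v$, and let $M$ be the maximum of $\|\Pi_{u,v}\|$ over these vectors. Then some unit vector of the form $e\otimes z$ lies within $9\sqrt{K/M}$ of both the range and the kernel of $\Pi$.
\end{lem}

\begin{proof}
The assertion is trivial unless $M\ge4K$. Let the maximum be attained at $u_0,v_0$. Choose an orthonormal basis $e_1,e_2$ of $\C^2$ in which $\Pi_{u_0,v_0}$ is upper triangular. For a unit vector $u$, write
\[
\Pi_{u_0,v_0}=\begin{pmatrix}a&m\\0&d\end{pmatrix},\qquad\Pi_{u,v_0}=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}.
\]
Here $|a|,|d|\le K$ and $|m|\ge M-K\geq M/2$, and all entries have modulus at most $M$. The number
\[
a\delta+d\alpha-m\gamma=\det\Pi_{u+u_0,v_0}-\det\Pi_{u,v_0}-\det\Pi_{u_0,v_0}
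\]
has modulus at most $6K^2$. Hence $|m\gamma|\le4KM$ and $|\gamma|\le8K$. It follows that
\[
|\delta|^2=\big|\delta\operatorname{Tr}\Pi_{u,v_0}-\det\Pi_{u,v_0}-\beta\gamma\big|\le11KM .
\]
Write $\Pi(e_2\otimes v_0)=e_1\otimes z+e_2\otimes z'$. Then $u_0^*z=m$, and $u^*z'=\delta$ for each $u$. So $\|z\|\ge M/2$ and $\|z'\|\le\sqrt{11KM}$. The vector $e_1\otimes z$ lies within $\|z'\|$ of the range of $\Pi$. It also lies within $\|z'\|+1$ of $(\Pi-1)(e_2\otimes v_0)$, which belongs to the kernel. Dividing by $\|z\|$ completes the proof.
\end{proof}

A product vector in both graphs would be a common eigenvector of $A'$ and $B'$. The hypothesis $\lambda\notin\mathcal E(x,y)$ excludes this even approximately.

\begin{prop}\label{prop:lsv}
With probability at least $1-CN^{-2}$, we have $\|(X_N-\lambda)^{-1}\|\le CN^7$.
\end{prop}

\begin{proof}
For a unit vector $e=(e^1,e^2)$, the distance from $e\otimes z$ to the graph of a matrix $Y$ is $\|\Lambda_Y(e)z\|$, where
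\[
\Lambda_Y(e)=(1+YY^*)^{-1/2}(e^2-e^1Y).
\]
We claim that there is $\delta\in(0,1)$ such that, for large $N$ and all unit vectors $e$,
\begin{equation}\label{eq:ranks}
Q_{\Lambda_{A'}(e)}(0,\delta)+Q_{\Lambda_B(e)}(0,\delta)\le1-\delta .
\end{equation}
If not, this fails along a subsequence with $\delta_N\to0$ and $e_N\to e$. Pass to the ultraproduct. The factors $(1+YY^*)^{-1/2}$ remain injective there. So the two spectral projections in \eqref{eq:ranks} become projections under the kernels of $e^2-e^1(\lambda-A_\uf)$ and $e^2-e^1B_\uf$, with total trace at least $1$. This is impossible if $e^1=0$. Otherwise it gives $m_x(\lambda-\beta)+m_y(\beta)\ge1$ for $\beta=e^2/e^1$, contrary to the choice of $\lambda$.

Fix $e$, and let $p$ and $q$ be the spectral projections of $|\Lambda_{A'}(e)|$ and $|\Lambda_B(e)|$ for $[0,\delta]$. Let $m$ and $k$ be the ranks of $1-p$ and $q$, so that $m-k\ge\delta N$. For a unit vector $z$, the variable $\|(1-p)Uz\|^2$ has the beta distribution with parameters $m$ and $N-m$. It is therefore at most $t$ with probability at most $2^Nt^m$. The unit sphere of the range of $q$ has an $\eps$-net of size at most $(3/\eps)^{2k}$. Hence
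\begin{equation}\label{eq:angle}
\|(1-p)Uz\|>\eps\|z\|\qquad\text{for all nonzero $z$ in the range of $q$},
\end{equation}
except on an event of probability at most
\[
(3/\eps)^{2k}\,2^N(2\eps)^{2m}\le(72\,\eps^{2\delta})^N.
\]
Choose $\eps=\eps(\delta)<1$ so that this is at most $2^{-N}$.

Put $\kappa=\eps\delta/4$, and suppose that a unit vector $e\otimes z$ is within $\kappa$ of the graphs of both $A'$ and $B'$. Then $\|(1-p)z\|\le\eps/4$ and $\|(1-q)U^*z\|\le\eps/4$. The vector $z_0=qU^*z$ satisfies $\|z_0\|\ge1/2$ and $\|(1-p)Uz_0\|\le\eps/2$, which violates \eqref{eq:angle}. Now let $e$ run over a finite $\kappa/2$-net of the unit sphere of $\C^2$. With probability at least $1-C2^{-N}$, no unit product vector is within $\kappa/2$ of both graphs. Lemmas \ref{lem:radius} and \ref{lem:product} then give $\|(X-\lambda)^{-1}\|\le M\le CN^7$.
\end{proof}

To count the other small singular values we compare with a free model. Let $u$ be a Haar unitary free from $M_N(\C)$. Let $P$ be a fixed selfadjoint $*$-polynomial in a unitary and in deterministic matrices of uniformly bounded norm. Parraud's estimate \cite[Theorem 1.1]{Par} implies, for $\psi\in C_c^\infty(\R)$, that
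\[
|\mathbb E\tr\psi(P(U))-\tau(\psi(P(u)))|\le CN^{-1}\|\psi\|_{C^7}.
\]
The function $U\mapsto\tr\psi(P(U))$ is $CN^{-1/2}\|\psi'\|_\infty$-Lipschitz for the Hilbert--Schmidt norm. An $L$-Lipschitz function on the unitary group deviates from its mean by more than $t$ with probability at most $2e^{-Nt^2/CL^2}$ \cite{MM}. Therefore
\begin{equation}\label{eq:free}
\mathbb P\Big(\big|\tr\psi(P(U))-\tau(\psi(P(u)))\big|>CN^{-1/2}\|\psi\|_{C^7}\Big)\le2e^{-N}.
\end{equation}
Since $A$ and $B$ need not have bounded norms, we apply this to a bounded substitute for $X-\lambda$.

\begin{prop}\label{prop:count}
Almost surely, for all large $N$ and all $r\ge N^{-1/30}$, we have $Q_{X_N}(\lambda,r)\le Cr$.
\end{prop}

\begin{proof}
The matrix
\[
T(U)=c_{A^*}(A+UBU^*-\lambda)\,Uc_BU^*
\]
is a fixed $*$-polynomial in $U$ and the contractions $c_{A^*},s_{A^*},c_B,s_B$. Its singular values are at most those of $X-\lambda$, so $Q_X(\lambda,r)\le Q_{T(U)}(0,r)$. We first show that, for large $N$,
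\begin{equation}\label{eq:Tu}
Q_{T(u)}(0,r)\le Cr,\qquad r>0 .
\end{equation}

Put $a=A$, $a'=uBu^*$ and $z=a+a'-\lambda$, so that $T(u)=c_{a^*}zc_{a'}$. The operators $a$ and $a'$ are free. Proposition \ref{prop:wegner} gives
\[
Q_z(0,r)\le2r\,g^0_{a+a'}(\lambda,r)\le Cr.
\]
Thus $z$ is injective and $\Theta_{z^{-1}}(R)\le C/R$.

By tightness, choose $L$ with $\Theta_A(L),\Theta_B(L)\le1/100$ for all $N$. Let $p,p_*,q,q_*$ be the spectral projections for $(L,\infty)$ of $|a|,|a^*|,|a'|,|a'^*|$. Free projections satisfy $\|pq\|\le\sqrt{\tau(p)}+\sqrt{\tau(q)}$ \cite{VDN}, so $\|pq\|,\|p_*q_*\|\le1/5$. The operators
\[
J_1=(1-q_*p_*q_*)^{-1}q_*(1-p_*),\qquad J_2=(1-q)p(1-pqp)^{-1}
\]
therefore have norm at most $2$. They satisfy $J_1p_*=0$, $J_1q_*=q_*$, $pJ_2=p$ and $qJ_2=0$.

Write $\equiv$ for equality up to an operator of norm at most $C$. Since $z\equiv p_*ap+q_*a'q$, we get
\[
J_1z\equiv a',\qquad zJ_2\equiv a,\qquad J_1zJ_2\equiv0 .
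\]
The identities $c_{a'}^{-1}=c_{a'}+s_{a'}^*a'$ and $c_{a^*}^{-1}=c_{a^*}+as_{a^*}$ now give operators $D_1,D_2$ of norm at most $C$ such that
\[
T(u)^{-1}=(s_{a'}^*J_1z+D_1)\,z^{-1}\,(zJ_2s_{a^*}+D_2)\equiv D_1z^{-1}D_2 .
\]
By \eqref{eq:tail} we obtain $\Theta_{T(u)^{-1}}(R)\le C/R$, which proves \eqref{eq:Tu}.

Take a smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-4,4]}$. Apply \eqref{eq:free} to $P=T^*T$ and $\psi(s)=\chi(s/r^2)$. For $N^{-1/30}\le r\le1$, the error is at most $CN^{-1/2}r^{-14}\le Cr$. So $Q_{T(U)}(0,r)\le Cr$ with probability at least $1-2e^{-N}$. A union bound over dyadic $r$, monotonicity in $r$, and the Borel--Cantelli lemma finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
We first check that $X_N\Rightarrow x+y$ almost surely. By Proposition \ref{prop:sub}, $A_N+uB_Nu^*\Rightarrow x+y$. Let $\psi\in C_c^\infty(\R)$. By \eqref{eq:tail}, replacing $A$ and $B$ with their truncations $A^L$ and $B^L$ changes $\tr\psi(|X-\lambda|^2)$ by at most $\|\psi'\|_1(\Theta_A(L)+\Theta_B(L))$. The same holds in the free model, and the bound is uniformly small for large $L$. The truncated models are compared by \eqref{eq:free}. Countably many $L$, $\psi$ and $\lambda$ suffice in view of \eqref{eq:shift}, so the convergence follows.

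Now fix $\lambda$ as above. By Propositions \ref{prop:lsv} and \ref{prop:count}, almost surely for large $N$ we have $Q_{X_N}(\lambda,r)=0$ for $r<N^{-8}$, and $Q_{X_N}(\lambda,r)\le C\max(r,N^{-1/30})$ for all $r$. Consequently
\begin{align*}
V_{X_N}(\lambda,\eta)-V_{X_N}(\lambda,0)&=\tfrac12\tr\log\big(1+\eta^2|X_N-\lambda|^{-2}\big)\\
&=\int_0^\infty\frac{\eta^2\,Q_{X_N}(\lambda,r)}{r(r^2+\eta^2)}\,dr\le C\eta+CN^{-1/30}\log N .
\end{align*}
By Fubini's theorem, almost surely \eqref{eq:ui} holds for almost every $\lambda$. The operator $x+y$ has a Brown measure by Theorem \ref{thm:cont}, so Proposition \ref{prop:brown}(2) completes the proof.
\end{proof}

The proof applies along any increasing sequence of dimensions. By conditioning, it also applies to random $A_N$ and $B_N$ which are independent of $U_N$ and converge almost surely. This lets us realize the limit laws of Section 3 with the number of summands growing at any rate.

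\begin{cor}
Let $k_N\to\infty$. Suppose that the matrices $x_N=A_N\in M_N(\C)$ satisfy the conditions of Theorem \ref{thm:crit}, with a nonscalar limit $S$. If $U_1,U_2,\dots$ are independent Haar unitaries of size $N$, then the eigenvalue distribution of $Z_N=\sum_{j\le k_N}U_jA_NU_j^*$ converges weakly to $\mu_S$ in probability.
\end{cor}

\begin{proof}
We first show that $Z_N\Rightarrow S$ in probability. Dropping $N$, we have
\[
\phi_N(0,\eta)=k\Big(\eta^2\tr\big[A(\eta^2+A^*A)^{-1}\big],\ -\eta\tr\big[A^*A(\eta^2+A^*A)^{-1}\big]\Big).
\]
Hence $\limsup_Nk\,\Theta_A(L)\to0$ as $L\to\infty$, while $k\tr A^L$ and $k\tr|A^L|^2$ are bounded for each $L\ge1$. By \eqref{eq:tail}, it suffices to compare the sum of $k$ rotated copies of $Y=A^L-\tr A^L$ with the sum of $k$ free copies. The free sums are bounded in norm \cite{V86}, so we only need to compare $*$-moments.

Consider the expectation of a $*$-moment of the rotated sum, or of a product of two such moments, with $m$ letters in all. The Weingarten formula \cite{Col} writes it as
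\[
\sum_\pi k(k-1)\cdots(k-|\pi|+1)\sum_\sigma c_N(\pi,\sigma)\tr_\sigma(Y).
\]
Here $\pi$ runs over the partitions of $\{1,\dots,m\}$, and $\sigma$ over the permutations preserving each block of $\pi$. The number $\tr_\sigma(Y)$ is a product of normalized traces of words in $Y$ and $Y^*$, one for each cycle of $\sigma$. The coefficients $c_N(\pi,\sigma)$ do not depend on $Y$ or $k$. They converge as $N\to\infty$, and their limits give the corresponding moment, or product of moments, of the free sum. A cycle of length one contributes $0$, and a longer cycle contributes at most $C\tr Y^*Y\le C/k$. Since $\sigma$ has at least $|\pi|$ cycles, $k^{|\pi|}|\tr_\sigma(Y)|\le C$. Thus the differences between the random and the free moments tend to zero in $L^2$, as required.

Now split $Z_N=Z_N'+Z_N''$ into two independent sums of $\lfloor k_N/2\rfloor$ and $\lceil k_N/2\rceil$ terms. By the above, both converge in probability to the operator $T$ associated with $\phi/2$. A sum of two free copies of $T$ has the Cauchy transform of $S$, so $T$ is nonscalar. The matrix $Z_N$ has the law of $Z_N'+UZ_N''U^*$ for an independent Haar unitary $U$. Apply Theorem \ref{thm:matrix} conditionally, along subsequences on which $Z_N'$ and $Z_N''$ converge almost surely.
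\end{proof}

For instance, suppose that $\tr A_N=0$, $\tr A_N^*A_N\to1$, $\tr A_N^2\to0$ and $\|A_N\|=o(\sqrt{k_N})$. The computation of Example \ref{ex:clt} shows that $k_N^{-1/2}\sum_{j\le k_N}U_jA_NU_j^*$ satisfies the circular law. This includes the case where $A_N$ is the nilpotent Jordan block and $k_N\to\infty$ arbitrarily slowly.

\end{document}
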